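# The Trudinger–Moser inequality with an arbitrary potential, and sharp constants on convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for every planar domain, the potentials $V$ for which the Trudinger–Moser inequality holds with the sharp exponent $4\pi$ under the constraint $\int(|\nabla u|^2-Vu^2)\le 1$. It holds if and only if the Robin function of $-\Delta-V$ is bounded above, and we find the optimal upper bound in terms of that function. The proof rests on a comparison principle: a bound for the regular part of a Green function on the diagonal implies a sharp bound everywhere. The same principle extends Druet's theorem on the three-dimensional Sobolev constant to arbitrary domains and singular potentials. For the Hardy potential of a convex domain, we prove Nguyen's Hardy–Moser–Trudinger conjecture for all $n\ge3$, and we disprove the Tertikas–Tintarev conjecture on the Hardy–Sobolev–Maz'ya constant for all $n\ge 6$.

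## 1. Introduction

For a domain $\Omega\subset\mathbb R^n$ put
$$Q_V(u)=\int_\Omega(|\nabla u|^2-Vu^2)\,dx,\qquad u\in C_c^\infty(\Omega).$$
Call $V$ *admissible* if $V\in L^1_{\rm loc}(\Omega)$, $V$ is locally bounded below, and $Q_V\ge0$. For $n=2$ let
$$M(V)=\sup\Big\{\int_\Omega(e^{4\pi u^2}-1)\,dx:\ u\in C_c^\infty(\Omega),\ Q_V(u)\le1\Big\}.$$
Tintarev [T] raised the problem of deciding when $M(V)$ is finite. The condition $Q_V\ge0$ is clearly necessary.

### Previous results

Finiteness was known in the following cases.

- $V=0$ on bounded domains (Moser [M]), and on domains with a Poincaré inequality (Battaglia–Mancini [BM]).
- $V=\lambda<\lambda_1(\Omega)$ on bounded domains (Adimurthi–Druet [AD], Tintarev [T]).
- $V=(1-|x|^2)^{-2}$ on the disc (Wang–Ye [WY]), and $V=1/(4d^2)$ on bounded convex domains, where $d=\operatorname{dist}(\cdot,\partial\Omega)$ (Lu–Yang [LY]).
- $V=-1$ on $\mathbb R^2$ (Ruf [R]). That is,
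$$C_{\rm Ruf}:=\sup\Big\{\int_{\mathbb R^2}(e^{4\pi w^2}-1):\ \|\nabla w\|_2^2+\|w\|_2^2\le1\Big\}<\infty .$$

Tintarev also treated a class of monotone radial potentials on the disc; see [AGM] for a recent account. Call $Q_V$ *weakly coercive* if $Q_V(u)\ge\delta(\int_Eu)^2$ for some $\delta>0$ and some nonempty open $E\Subset\Omega$. He asked whether weak coercivity suffices for all potentials in the local Kato class, and what condition is needed on unbounded domains.

### The characterization

Let $\Gamma(x)=\frac1{2\pi}\log\frac1{|x|}$ if $n=2$, and $\Gamma(x)=\frac1{4\pi|x|}$ if $n=3$. Let $G_V$ be the minimal Green function of $-\Delta-V$, and let
$$\tau_V(x)=\lim_{y\to x}\big(G_V(x,y)-\Gamma(x-y)\big)$$
be its Robin function. For a general admissible $V$, both are defined by monotone approximation (Section 2) and may equal $+\infty$.

In the plane put $r_V=e^{2\pi\tau_V}$. If $V=0$ and $\Omega$ is simply connected, this is the conformal radius. We write $\gamma$ for Euler's constant.

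**Theorem 1.** *Let $\Omega\subset\mathbb R^2$ be any domain, let $V$ be admissible, and let $R_V=\sup_\Omega r_V\in(0,\infty]$. Then*
$$\pi e\,R_V^2\ \le\ M(V)\ \le\ \tfrac14e^{2\gamma}\,C_{\rm Ruf}\,R_V^2 .$$
*In particular, $M(V)<\infty$ if and only if $\sup_\Omega\tau_V<\infty$. The upper bound is an equality when $\Omega=\mathbb R^2$ and $V$ is a negative constant.*

No symmetry, sign condition, compactness or boundary regularity is assumed. Section 5 gives an explicit form of the criterion. It shows that the answer to Tintarev's question on the Kato class is negative, and that the example in the abstract of [T] does not in fact satisfy the inequality.

The main tool is the next theorem. Let $\Gamma_m$ be the fundamental solution of $-\Delta+m^2$, and $\sigma_m$ its (constant) Robin function:
$$n=2,\ m>0:\quad \Gamma_m(x)=\frac{K_0(m|x|)}{2\pi},\qquad \sigma_m=\frac1{2\pi}\log\frac{2e^{-\gamma}}m;$$
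$$n=3,\ m\ge0:\quad \Gamma_m(x)=\frac{e^{-m|x|}}{4\pi|x|},\qquad \sigma_m=-\frac m{4\pi}.$$

**Theorem 2 (comparison principle).** *Let $n\in\{2,3\}$ and let $V$ be admissible. If $\tau_V\le\sigma_m$ in $\Omega$, then $G_V(x,y)\le\Gamma_m(x-y)$ for all $x\ne y$ in $\Omega$.*

Let $S$ be the sharp Sobolev constant of $\mathbb R^3$.

**Theorem 3.** *For any domain $\Omega\subset\mathbb R^3$ and any admissible $V$, the following are equivalent:*

1. *$Q_V(u)\ge S\|u\|_6^2$ for all $u\in C_c^\infty(\Omega)$;*
2. *$\tau_V\le0$ in $\Omega$;*
3. *$G_V(x,y)\le 1/(4\pi|x-y|)$ for all $x\neq y$ in $\Omega$.*

For smooth bounded domains and regular coercive potentials, (1)⇔(2) was conjectured by Brezis [B] and proved by Druet [D] using blow-up analysis. The general case and the equivalence with (3) appear to be new.

### Convex domains

For convex $\Omega\subsetneq\mathbb R^n$ put
$$H(u)=\int_\Omega\Big(|\nabla u|^n-\Big(\frac{n-1}n\Big)^n\frac{|u|^n}{d^n}\Big)dx,\qquad \alpha_n=n|\mathbb S^{n-1}|^{1/(n-1)},\qquad n'=\frac n{n-1}.$$
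Nguyen [N] proved the next inequality for the unit ball. He conjectured that the integral stays bounded on every bounded convex domain, which is the higher-dimensional form of the Wang–Ye conjecture. We prove this with a constant independent of the domain.

**Theorem 4.** *Let $n\ge3$ and $0\le\beta<n$. For every bounded convex domain $\Omega\subset\mathbb R^n$ and every $u\in C_c^\infty(\Omega)$ with $H(u)\le1$,*
$$\int_\Omega e^{(1-\beta/n)\alpha_n|u|^{n'}}|x|^{-\beta}dx\le C(n,\beta)\int_\Omega|x|^{-\beta}dx .$$

Finally, for $n\ge3$ and $2^*=2n/(n-2)$, let $S(\Omega)$ be the best constant in the Hardy–Sobolev–Maz'ya inequality
$$\int_\Omega\Big(|\nabla u|^2-\frac{u^2}{4d^2}\Big)dx\ge S(\Omega)\|u\|_{2^*}^2. \tag{1}$$
Frank and Loss [FL] proved that $S(\Omega)$ has a positive lower bound, depending only on $n$, over all convex domains. Tertikas and Tintarev [TT] conjectured that $S(\Omega)=S(\mathbb R^n_+)$ for convex $\Omega$. The question is repeated in [BFL] and [FL], and equality is known for balls [BFL].

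**Theorem 5.** *For every $n\ge6$, $S(\mathbb R^{n-1}\times(0,2))<S(\mathbb R^n_+)$. The same strict inequality holds for some bounded convex domains.*

We do not settle this conjecture for $n=3,4,5$.

## 2. Green functions

Let $n\in\{2,3\}$ and let $V$ be admissible. Exhaust $\Omega$ by smooth bounded domains $D_1\Subset D_2\Subset\cdots$, and put $V_j=\min(V,j)$. The first Dirichlet eigenvalue of $-\Delta-V_j$ is nonnegative on $D_{j+1}$, hence positive on $D_j$. Let $G_j$ be the Dirichlet Green function of this operator on $D_j$. Since $V_j$ is bounded there, the following standard facts hold.

- $G_j$ is positive and symmetric. Away from $y$, the function $G_j(\cdot,y)$ is in $W^{2,s}$ up to the boundary for all $s<\infty$, hence is $C^1$. Near $\partial D_j$ it is comparable to the distance to $\partial D_j$, by Hopf's lemma.
- $G_j(x,y)-\Gamma(x-y)$ extends continuously to $D_j\times D_j$, and its $x$-gradient is $O(\log\frac1{|x-y|})$ as $x\to y$. This follows from the resolvent identity $G_j=G_j^0+G_j^0V_jG_j$, where $G_j^0$ is the Green function of $-\Delta$ on $D_j$. The function $\Gamma_m-\Gamma$ has the same two properties.
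- $G_j\le G_{j+1}$.

Let $\tau_j(x)$ be the value of $G_j-\Gamma$ at $(x,x)$. We define $G_V=\lim G_j$ and $\tau_V=\lim\tau_j$. Both limits are increasing and independent of the exhaustion. If $V$ is locally bounded and $G_V$ is finite off the diagonal, Harnack's inequality shows that $\tau_V$ is the usual Robin function.

## 3. Proof of Theorem 2

Fix $j$ and write $D,G,\tau$ for $D_j,G_j,\tau_j$. Then $\tau\le\sigma_m$, and it suffices to prove $G(x,y)\le\Gamma_m(x-y)$.

Fix $p\in D$ and let $u=G(\cdot,p)$. The ratio $u/\Gamma_m(\cdot-p)$ extends continuously to $\overline D$, with value $1$ at $p$ and $0$ on $\partial D$. Suppose that its maximum $c$ exceeds $1$. It is then attained at some $q\in D\setminus\{p\}$. Put
$$\tilde u=c\,\Gamma_m(\cdot-p),\qquad v=G(\cdot,q),\qquad \tilde v=\Gamma_m(\cdot-q).$$
Then
$$u\le\tilde u\ \text{ in }D,\qquad u(q)=\tilde u(q),\qquad \nabla u(q)=\nabla\tilde u(q). \tag{2}$$

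We show that $\tau(q)>\sigma_m$, which is a contradiction. The idea is that of Rayleigh's monotonicity law: dividing by $u$ removes the potential and leaves a medium of conductivity $u^2\le\tilde u^2$.

Set $k=v/u$ and $h=\tilde v/\tilde u$, and define
$$I=u^2\nabla k=u\nabla v-v\nabla u,\qquad J=\tilde u^2\nabla h=\tilde u\nabla\tilde v-\tilde v\nabla\tilde u .$$
The field $I$ is divergence free in $D\setminus\{p,q\}$, and $J$ is divergence free in $\mathbb R^n\setminus\{p,q\}$. Let
$$Z=h(J-I)+(k-h)I\ \text{ in }D,\qquad Z=hJ\ \text{ outside }D.$$
Near $\partial D$ the function $k$ is bounded and $I\to0$, so $Z$ is continuous across $\partial D$. Moreover
$$\operatorname{div}Z=\begin{cases}(\tilde u^2-u^2)|\nabla h|^2+u^2|\nabla(h-k)|^2&\text{in }D\setminus\{p,q\},\\ \tilde u^2|\nabla h|^2&\text{outside }\overline D.\end{cases}$$
This is nonnegative by (2). Its integral is positive, because $h$ is not constant outside a large ball.

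Apply the divergence theorem on a large ball with the balls $B_r(p)$ and $B_r(q)$ removed. There are three boundary terms.

*At infinity.* The function $h$ is bounded. The field $J$ decays exponentially if $m>0$, and is $O(|x|^{-3})$ if $n=3$ and $m=0$. The flux tends to $0$.

*At $p$.* We have $h,k\to0$ and $|I|+|J|=O(r^{1-n})$. The flux tends to $0$.

*At $q$.* By (2), $\tilde u-u=o(r)$ and $\nabla(\tilde u-u)=o(1)$. Write
$$J-I=(\tilde u-u)\nabla\tilde v+u\nabla(\tilde v-v)-\tilde v\nabla(\tilde u-u)-(\tilde v-v)\nabla u .$$
For $n=3$ this is $o(1/r)$, while $h=O(1/r)$. For $n=2$, both $J-I$ and $h$ are $O(\log\frac1r)$. In either case the flux of $h(J-I)$ tends to $0$. Next,
$$k-h=\frac{v-\tilde v}u+\frac{\tilde v(\tilde u-u)}{u\tilde u}\longrightarrow\frac{\tau(q)-\sigma_m}{u(q)} .$$
Finally $|I|=O(r^{1-n})$, and the flux of $I$ into $B_r(q)$ tends to $u(q)$.

Adding the three terms gives
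$$\tau(q)-\sigma_m=\int_{\mathbb R^n\setminus\{p,q\}}\operatorname{div}Z\,dx>0 .$$
This contradiction proves the theorem. ∎

## 4. Proofs of Theorems 1 and 3

We pass from kernel bounds to inequalities by duality, as in [BFL]. Suppose $G_V\le\Gamma_m$. Let $u\in C_c^\infty(\Omega)$, and let $f\ge0$ be bounded with compact support in $\Omega$. For large $j$, the Cauchy–Schwarz inequality for $Q_{V_j}$ gives $(\int f|u|)^2\le Q_{V_j}(u)\langle f,G_jf\rangle$. Since $Q_{V_j}(u)\to Q_V(u)$,
$$\Big(\int f|u|\Big)^2\le Q_V(u)\,\langle f,\Gamma_m*f\rangle. \tag{3}$$

### Upper bound in Theorem 1

Assume $R_V<\infty$ and take $m=2e^{-\gamma}/R_V$. Then $\tau_V\le\sigma_m$, so (3) holds by Theorem 2.

Let $\Phi(t)=e^{4\pi t^2}-1$, and let $u\not\equiv0$ satisfy $Q_V(u)\le1$. Put
$$f=\Phi'(|u|),\qquad E=\langle f,\Gamma_m*f\rangle,\qquad w=E^{-1/2}\,\Gamma_m*f .$$
Then $\|\nabla w\|_2^2+m^2\|w\|_2^2=1$, and $\int fw=\sqrt E\ge\int f|u|$ by (3). By convexity of $\Phi$,
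$$\int_{\mathbb R^2}\Phi(w)\ge\int\Phi(|u|)+\int f\,(w-|u|)\ge\int_\Omega\Phi(u).$$
By scaling, the left side is at most $C_{\rm Ruf}/m^2=\frac14e^{2\gamma}C_{\rm Ruf}R_V^2$.

For $V=-m^2$ on $\mathbb R^2$ we have $\tau_V=\sigma_m$ and $M(V)=C_{\rm Ruf}/m^2$, so equality holds.

### Lower bound in Theorem 1

For $V=0$ this bound is the concentration level of Carleson–Chang [CC] and Flucher [F].

Fix $j$, a point $x_0\in D_j$, and a bounded, compactly supported probability density $f$ on $\mathbb R^2$. Let $f_\varepsilon(x)=\varepsilon^{-2}f((x-x_0)/\varepsilon)$. As $\varepsilon\to0$,
$$E_\varepsilon:=\langle f_\varepsilon,G_jf_\varepsilon\rangle=\frac1{2\pi}\log\frac1\varepsilon+\langle f,\Gamma*f\rangle+\tau_j(x_0)+o(1).$$
The function $u=E_\varepsilon^{-1/2}G_jf_\varepsilon\in H^1_0(D_j)$ satisfies $Q_{V_j}(u)=1$ and $\int f_\varepsilon u=\sqrt{E_\varepsilon}$. Since $Q_V\le Q_{V_j}$, density and Fatou's lemma give $\int\Phi(u)\le M(V)$. By Jensen's inequality, applied twice,
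$$\int_{\{f_\varepsilon>0\}}e^{4\pi u^2}\ge\exp\int f_\varepsilon\,(4\pi u^2-\log f_\varepsilon)\ge\exp\Big(4\pi E_\varepsilon-\int f\log f-2\log\frac1\varepsilon\Big).$$
The measure of $\{f_\varepsilon>0\}$ tends to zero. Therefore
$$M(V)\ge e^{4\pi\tau_j(x_0)}\exp\Big(4\pi\langle f,\Gamma*f\rangle-\int f\log f\Big).$$

Let $f$ run through normalized truncations of $f_*=\pi^{-1}(1+|x|^2)^{-2}$. We have $\Gamma*f_*=-\frac1{4\pi}\log(1+|x|^2)$ and $\int f_*\log(1+|x|^2)=1$. So the last exponent tends to $-1+(\log\pi+2)$, and $M(V)\ge\pi e\cdot e^{4\pi\tau_j(x_0)}$. Now take the supremum over $j$ and $x_0$. ∎

### Proof of Theorem 3

The implication (2)⇒(3) is Theorem 2 with $m=0$.

For (3)⇒(1), take $f=|u|^5$ in inequality (3) and use the dual Sobolev inequality $\langle f,\Gamma*f\rangle\le S^{-1}\|f\|_{6/5}^2$.

The implication (1)⇒(2) is the classical test function argument, in dual form. Statement (1) gives $\langle f,G_jf\rangle\le S^{-1}\|f\|_{6/5}^2$. Suppose $\tau_j(x_0)>0$. Then $G_j\ge\Gamma+\delta$ on $B\times B$, for some $\delta>0$ and some ball $B$ centred at $x_0$.

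Let $b$ be the positive multiple of $(\varepsilon^2+|x-x_0|^2)^{-1/2}$ with $\|b\|_6=1$, so that $\Gamma*b^5=S^{-1}b$. For $f=b^5\mathbf 1_B$ we have $\|f\|_{6/5}\le1$ and
$$\langle f,G_jf\rangle\ge S^{-1}\Big(1-2\int_{B^c}b^6\Big)+\delta\Big(\int_Bb^5\Big)^2\ge S^{-1}-C\varepsilon^3+c\,\varepsilon .$$
This is a contradiction for small $\varepsilon$. ∎

## 5. Explicit criteria in the plane

Let $G^0$ and $\tau^0$ be the Green and Robin functions of $-\Delta$ on $\Omega$.

**Corollary 6.** *Let $\Omega\subset\mathbb R^2$ be bounded, let $V\ge0$ be admissible, and put $N(x)=\int_\Omega V(y)\,G^0(x,y)^2dy$.*

*(a) If $M(V)<\infty$, then $\sup(\tau^0+N)<\infty$.*

*(b) Suppose $\int Vu^2\le\theta\int|\nabla u|^2$ on $C_c^\infty(\Omega)$ for some $\theta<1$. If $\sup\big(\tau^0+N/(1-\theta)\big)<\infty$, then $M(V)<\infty$.*

*In particular, if such a $\theta$ exists and $V$ has compact support in $\Omega$, then*
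$$M(V)<\infty\iff\sup_{x\in\Omega}\int V(y)\log^2|x-y|\,dy<\infty .$$

*Proof.* Put $T=V_j^{1/2}G_j^0V_j^{1/2}$ and $g=V_j^{1/2}G_j^0(x,\cdot)$, and let $\tau_j^0$ be the Robin function of $G^0_j$. As an operator on $L^2(D_j)$, $0\le T<1$, and $T\le\theta$ in case (b). The resolvent identity gives
$$\tau_j(x)-\tau_j^0(x)=\langle g,(1-T)^{-1}g\rangle .$$
Letting $j\to\infty$ gives $\tau_V\ge\tau^0+N$, and in case (b) also $\tau_V\le\tau^0+N/(1-\theta)$. Now apply Theorem 1.

For the last assertion, note that $G^0-\Gamma$ is bounded above on $\Omega\times\Omega$ and bounded on its compact subsets. ∎

The Kato class involves only the first power of the logarithm, and that is not enough.

**A counterexample.** On the unit disc let $t=\log\frac1{|x|}$ and
$$V=\frac1{4|x|^2t^2\max\{\sqrt t,1\}} .$$
This potential is in the local Kato class. It is weakly coercive by Leray's inequality $\int|\nabla u|^2\ge\int u^2/(4|x|^2t^2)$. But $N(0)=\infty$, so $M(V)=\infty$.

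This is the potential in the abstract of [T], so we also check the conclusion directly. For $u=\min(t,L)$ with $L>1$,
$$Q_V(u)\le2\pi L-2\pi\int_1^L\frac{dt}{4\sqrt t}=2\pi L-\pi(\sqrt L-1).$$
Hence $4\pi L^2/Q_V(u)\ge2L+\sqrt L-1$, and
$$\int_{|x|<e^{-L}}e^{4\pi u^2/Q_V(u)}dx\ge\pi e^{\sqrt L-1}\to\infty .$$

Thus the hypothesis $|x|^2t^{2+\alpha}V\to0$ in [T, Theorem 2.4 of the arXiv version] is not sufficient for every $\alpha>0$. The step of that proof which fails is the assertion that $s(r)/r$ has a positive limit at $0$.

The same computation applies to $V\mathbf 1_{\{t>1\}}$. For this potential, Leray's inequality shows that $\psi(u)=\int_{\{t>1\}}Vu^2$ is sequentially weakly continuous on $H_0^1$, and that $\psi(u)<\|\nabla u\|_2^2$ for $u\neq0$. This disproves the conjecture of Adimurthi, recorded in [T], that these two properties suffice.

**The Hardy potential.** Let $\Omega\ne\mathbb R^2$ be simply connected, with conformal radius $r_\Omega$, and let $V=r_\Omega^{-2}$. Then $Q_V$ is the form of $-\Delta_{\mathbb H^2}-\frac14$, which has a Green function. Conformal invariance gives $r_V=c\,r_\Omega$ with a universal constant $c$. By Theorem 1 and Koebe's theorem, $M(V)<\infty$ exactly when $\Omega$ has finite inradius. This contains the inequalities of [WY] and [LY] quoted above.

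## 6. Proof of Theorem 4

We use the uniform bound of Frank and Loss in (1), and Nguyen's theorem on the ball [N, Theorem 1.1]. The latter states that for $w\in W_0^{1,n}(B(0,1))$,
$$\int|\nabla w|^n-\Big(\frac{2(n-1)}n\Big)^n\int\frac{|w|^n}{(1-|x|^2)^n}\le1\ \Longrightarrow\ \int_{B(0,1)} e^{(1-\beta/n)\alpha_n|w|^{n'}}|x|^{-\beta}\le C(n,\beta). \tag{4}$$
The functional on the left is nonnegative.

Replacing $u$ by $|u|$, we work with nonnegative Lipschitz functions of compact support in $\Omega$. The constants $c,C$ depend only on $n$ and $\beta$.

**Step 1: local coercivity.** We claim that for $x_0\in\Omega$ and $B=B(x_0,d(x_0)/2)$,
$$\int_B\big(|\nabla u|^n+u^nd^{-n}\big)\le C\,H(u). \tag{5}$$

Put $\kappa=\frac{n-1}n$, $a=\kappa u\nabla d/d$, $b=\nabla u-a$ and $g=u^{n/2}d^{-(n-1)/2}$. We use the elementary inequality
$$\mathcal L:=|a+b|^n-|a|^n-n|a|^{n-2}a\cdot b\ge c\,(|b|^n+|a|^{n-2}|b|^2).$$
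Since $|\nabla d|=1$ almost everywhere, expanding gives
$$H(u)=\int\mathcal L+\kappa^{n-1}P,\qquad P:=\int\nabla d\cdot\nabla(g^2).$$
Here $P\ge0$, because $d$ is concave.

We also have $d|\nabla g|^2=\frac{n^2}4(u/d)^{n-2}|b|^2\le C\mathcal L$. So for $z=\sqrt d\,g$, inequality (1) gives
$$c\,\|z\|_{2^*}^2\le\int\Big(|\nabla z|^2-\frac{z^2}{4d^2}\Big)=\int d|\nabla g|^2+\frac P2\le C\,H(u).$$
By Hölder's inequality, $\int_Bu^nd^{-n}=\int_Bz^2d^{-2}\le C\|z\|_{2^*}^2$. Finally, $|\nabla u|^n\le C(\mathcal L+u^nd^{-n})$. This proves (5).

**Step 2: truncation on a well-chosen sphere.** Let $H(u)\le1$. After a dilation we may assume $d(x_0)=2$. Write $B_s=B(x_0,s)$, so that $1\le d\le3$ on $B_1$.

For $\rho\in(0,\frac14]$, to be fixed below, let
$$T=\min_{\rho\le s\le2\rho}\ \max_{\partial B_s}u ,$$
and let $s_0$ attain the minimum. Put $w=(u-T)_+\mathbf 1_{B_{s_0}}$ and $u_1=u-w$. Both are nonnegative Lipschitz functions, and $\max_{\partial B_s}u_1\ge T$ for all $s\in[\rho,2\rho]$.

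On an $(n-1)$-dimensional sphere, $W^{1,n}$ embeds in $L^\infty$. Apply this on each $\partial B_s$ and average over $s$. Then use the embedding $W^{1,n}(B_1)\subset L^{2n}(B_1)$ and (5). This gives
$$T^n\le C\int_{B_{2\rho}}\big(|\nabla u_1|^n+\rho^{-n}u_1^n\big)\le C\rho^{-n/2}H(u_1).$$
Put $E(w)=\int(|\nabla w|^n-2^{n-1}w^n)$. Then
$$1\ge H(u)=H(u_1)+\int|\nabla w|^n-\kappa^n\int_{\{w>0\}}\frac{(w+T)^n-T^n}{d^n}\ge E(w)+(c\rho^{n/2}-C\rho^n)T^n .$$
Fix $\rho=\rho(n)$ so small that $\delta:=c\rho^{n/2}-C\rho^n>0$. Thus $E(w)+\delta T^n\le1$.

**Step 3: conclusion.** The potential in (4), rescaled to a ball of radius $2\rho$, is at least $(2\rho)^{-n}\ge2^n$. So $E$ dominates the rescaled functional in (4), and $E(w)>0$ unless $w=0$.

Let $\tilde w=w/E(w)^{1/n}$, with $\tilde w=0$ if $w=0$. As in [R] and [LL], the energy saved pays for the additive constant $T$. Indeed, on $B_\rho$, Hölder's inequality for sums gives
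$$u^{n'}\le\Big(E(w)^{1/n}\,\tilde w+(\delta^{1/n}T)\,\delta^{-1/n}\Big)^{n'}\le\tilde w^{n'}+\delta^{-1/(n-1)} .$$
We deduce that
$$\int_{B_\rho}e^{(1-\beta/n)\alpha_nu^{n'}}|x|^{-\beta}\le C\int_{B_\rho}|x|^{-\beta}, \tag{6}$$
by considering two cases.

- If $|x_0|\ge2\rho$, the weight is comparable to a constant on $B_\rho$. Apply (4) with $\beta=0$ to $\tilde w$.
- If $|x_0|<2\rho$, replace $\tilde w$ by its Schwarz symmetrization about the origin, which does not increase $E$. By the Hardy–Littlewood inequality and (4), the left side of (6) is at most $C\rho^{n-\beta}$. This is comparable to the right side.

Undoing the dilation, (6) holds on every ball $B(x_0,\rho\,d(x_0)/2)$. These balls lie in $\Omega$, and a Whitney subfamily covers $\Omega$ with overlap bounded in terms of $n$. Summing over that subfamily proves the theorem. ∎

## 7. Proof of Theorem 5

Let $\Sigma=\mathbb R^{n-1}\times(0,2)$. Let $G_+$ and $G_\Sigma$ be the Green functions of the Friedrichs extensions of $-\Delta-1/(4d^2)$ on $\mathbb R^n_+$ and on $\Sigma$. The slab is the smaller domain but has the larger potential. We show that for $n\ge6$ the larger potential wins near a boundary point.

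**Step 1: the two kernels.** Write $x=(x',t)$ and $y=(y',s)$. Take the Fourier transform in $x'-y'$, with frequency $\xi$ and $k=|\xi|$.

The solution selected by the Friedrichs condition at $t=0$ is $\phi(t)=\sqrt t\,I_0(kt)$. For $s\le t\le1$, the one-dimensional Green functions of the half-line and of $(0,2)$ therefore have the form
$$\sqrt{st}\,I_0(ks)K_0(kt)\qquad\text{and}\qquad\sqrt{st}\,I_0(ks)\big[K_0(kt)+c(k)I_0(kt)\big].$$
By symmetry about $t=1$, the second equals $\phi(1)/(2\phi'(1))$ at $s=t=1$. Hence
$$c(k)=\frac1{W(k)}-\frac{K_0(k)}{I_0(k)},\qquad W=I_0^2+2kI_0I_1=(kI_0^2)' .$$
For $s,t<1$ we obtain $G_\Sigma(x,y)-G_+(x,y)=\sqrt{st}\,\mathcal R(x,y)$, where
$$\mathcal R(x,y)=(2\pi)^{1-n}\int_{\mathbb R^{n-1}}c(|\xi|)\,I_0(|\xi|s)\,I_0(|\xi|t)\,e^{i\xi\cdot(x'-y')}d\xi .$$
We have $c(k)=O(|\log k|)$ at $0$ and $c(k)=O(e^{-2k})$ at infinity. So $\mathcal R$ is continuous near $(0,0)$, and $\mathcal R(0,0)$ is a positive multiple of $\int_0^\infty c(k)k^{n-2}dk$.

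**Step 2: $\mathcal R(0,0)>0$ for $n\ge6$.** Let
$$A=(4k^2-1)I_0^2-(I_0+2kI_1)^2 .$$
The identities $I_0'=I_1$, $(kI_1)'=kI_0$ and $(K_0/I_0)'=-1/(kI_0^2)$ give
$$-kc'=\frac A{2W^2},\qquad kA'-A=2I_0^2 .$$
Integrating by parts,
$$\int_0^\infty c\,k^{n-2}dk=\frac1{2(n-1)}\int_0^\infty\frac{A\,k^{n-2}}{W^2}\,dk .$$

We have $I_0^2=\sum_ja_jk^{2j}$ with $a_j=(2j)!/(4^j\,j!^4)$. Since $A$ is even, it follows that
$$A=\sum_j\frac{2a_j}{2j-1}k^{2j}=-2+k^2+\frac{k^4}{16}+\frac{k^6}{288}+\cdots,$$
$$W=\sum_j(2j+1)a_jk^{2j}=1+\frac32k^2+\frac{15}{32}k^4+\cdots .$$
All omitted coefficients are positive. So $A$ is increasing and has a single positive zero $k_0<\sqrt2$. Consequently $Ak^{n-2}\ge k_0^{n-6}Ak^4$ for all $k>0$, and it suffices to prove $\int_0^\infty Ak^4W^{-2}dk>0$.

*The negative part.* The series give $-A\le2-k^2$. With the arithmetic–geometric mean inequality they also give $W^2\ge6k^2$ and $W^2\ge8k^4$. So the negative part of the integral is at most
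$$\frac16\int_0^1(2-k^2)k^2dk+\frac18\int_1^{\sqrt2}(2-k^2)\,dk=\frac7{90}+\frac{4\sqrt2-5}{24}<0.106 .$$

*The positive part.* For $z=k^2\in[3,9]$,
$$\frac A{k^4}\ge\frac1{16}+\frac1z-\frac2{z^2}+\frac z{288}\ge0.18 .$$
Indeed, the middle expression first increases and then decreases on $[3,9]$, and it exceeds $0.18$ at both endpoints.

The function $W/k^4$ is convex. Its values at $k=\sqrt3,\,2,\,3$ are $1.306\ldots$, $1.231\ldots$ and $1.723\ldots$. Bounding it above by its chords gives
$$\int_{\sqrt3}^3\frac{Ak^4}{W^2}\,dk\ge0.18\Big(\frac{2-\sqrt3}{1.31\cdot1.24}+\frac1{1.24\cdot1.73}\Big)>0.113 .$$

Hence $\mathcal R(0,0)>0$. By continuity and scaling, there are $a,\eta>0$ such that for all $R>0$,
$$G_{R\Sigma}(x,y)\ge G_+(x,y)+\eta R^{1-n}\sqrt{st}\qquad\text{for }x,y\in\mathbb R^n_+\text{ with }|x|,|y|<aR. \tag{7}$$

**Step 3: the test function.** We use the following known facts. For $n\ge4$, the constant $S_+=S(\mathbb R^n_+)$ is attained by a positive function $u$ in the completion of $C_c^\infty(\mathbb R^n_+)$ under the form in (1) [TT]. The function $v=t^{(n-2)/2}u$ is radially decreasing about a point of hyperbolic space $\mathbb H^n$, and lies in $L^p(\mathbb H^n)$ for $2<p\le2^*$ [MS].

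Normalize $\|u\|_{2^*}=1$ and take the centre to be $(0,1)$. With $f=u^{2^*-1}$, the Euler–Lagrange equation reads $G_+f=S_+^{-1}u$.

The hyperbolic distance $\varrho$ to the centre satisfies $\cosh\varrho=(1+|x|^2)/(2t)$. Fix $p\in(2,2^*)$. Since $v$ is radially decreasing and in $L^p(\mathbb H^n)$, for large $|x|$ we have
$$v\le Ce^{-(n-1)\varrho/p}\le C\,(t/|x|^2)^{(n-1)/p}.$$
Put $\mu=(n-1)2^*/p$, so that $\mu>n-1$. Then
$$\int_{|x|>aR}u^{2^*}dx\le C\int_{|x|>aR}t^{\mu-n}|x|^{-2\mu}dx=O(R^{-\mu}).$$

Let $f_R=f\mathbf 1_{\{|x|<aR\}}$, so that $\|f_R\|_{2n/(n+2)}\le1$. By duality, dilation invariance and (7),
$$\frac1{S(\Sigma)}\ge\langle f_R,G_{R\Sigma}f_R\rangle\ge\frac1{S_+}\Big(1-2\int_{|x|>aR}u^{2^*}\Big)+\eta R^{1-n}\Big(\int f_R\sqrt t\,dx\Big)^2 .$$
Since $\mu>n-1$, the right side exceeds $1/S_+$ for large $R$. Thus $S(\Sigma)<S_+$.

Finally, choose a function in $C_c^\infty(\Sigma)$ whose quotient in (1) is less than $S_+$. For large $\ell$, the cylinder $\{|x'|<\ell\}\times(0,2)$ has the same distance function as $\Sigma$ on the support of this function. That cylinder is a bounded convex counterexample. ∎
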